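\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\supp}{\operatorname{supp}}

\title{Sharp decoupling constants for short generalized Dirichlet sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact order of the $\ell^2L^p$ decoupling constant for short generalized Dirichlet sequences, for every $p\ge2$. For a partition into $H$ pieces the constant is bounded if $p<6$ and grows like $(\log H)^{1/6}$ if $p=6$. We deduce this from the same bounds for uniformly convex plane curves, where the endpoint is new even for the parabola.
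\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the size of the constant in the decoupling inequality of Fu, Guth and Maldague \cite{FGM} for functions on $\R$ with Fourier support near a convex sequence. The model for that inequality is the parabola. Cover the $H^{-2}$-neighborhood of $\{(t,t^2):0\le t\le1\}$ by $H$ caps of size $H^{-1}\times H^{-2}$, and let $f_\nu$ have Fourier support in the $\nu$-th cap. Bourgain and Demeter \cite{BD} proved that for $2\le p\le 6$,
\[
\Big\|\sum_\nu f_\nu\Big\|_{L^p(\R^2)}\lesssim_\e H^\e\Big(\sum_\nu\|f_\nu\|_{L^p(\R^2)}^2\Big)^{1/2}.
\]
An example of Bourgain \cite{B} shows that a factor $(\log H)^{1/6}$ is needed at $p=6$. We will show that nothing more is needed, either for the parabola or for the following sequences from \cite{FGM}.

\begin{definition}
Let $N\ge2$ and $\theta\in(0,1]$. A finite real sequence $\{a_n\}$ is a \emph{generalized Dirichlet sequence} with parameters $N,\theta$ if
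\[
a_2-a_1\in\Big[\frac1{4N},\frac4N\Big],\qquad a_{n+1}-2a_n+a_{n-1}\in\Big[\frac{\theta}{4N^2},\frac{4\theta}{N^2}\Big].
\]
We call it \emph{short} if it has at most $(N/\theta)^{1/2}$ terms.
\end{definition}

The short sequences of \cite{FGM} have $N^{1/2}$ terms, so they are included. The main example, with $\theta=1$, is the reflection of $\{\log n\}_{N<n\le N+N^{1/2}}$.

The decoupling set-up is as follows. Let $H\ge2$ and $L\ge1$ be integers, and suppose the sequence has $HL$ terms. Put $\Delta=\theta L^2/N^2$ and
\[
I_\nu=\bigcup_{(\nu-1)L<n\le\nu L}[a_n-\Delta,a_n+\Delta],\qquad \nu=1,\dots,H.
\]
These sets form the canonical partition of the $\Delta$-neighborhood of the sequence. Define
\[
\Lambda_p(H)=\begin{cases}1&\text{if }2\le p<6,\\ (\log H)^{1/6}&\text{if }p=6,\\ H^{1/2-3/p}&\text{if }6<p<\infty.\end{cases}
\]
Our main result is the following.

\begin{theorem}\label{main}
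Let $\{a_n\}_{n=1}^{HL}$ be a short generalized Dirichlet sequence and let $2\le p<\infty$. Then
\begin{equation}\label{maineq}
\Big\|\sum_{\nu=1}^H f_\nu\Big\|_{L^p(\R)}\lesssim_p\Lambda_p(H)\Big(\sum_{\nu=1}^H\|f_\nu\|_{L^p(\R)}^2\Big)^{1/2}
\end{equation}
whenever $\supp\widehat{f_\nu}\subset I_\nu$. The implicit constant depends only on $p$.
\end{theorem}

In \cite[Theorems 1.2 and 4.1]{FGM} the factor is $C_\e N^\e\log^C(\theta^{-1}+1)$, for $2\le p\le6$. The factor $\Lambda_p(H)$ is optimal up to a constant for all $p,H,L,\theta$. For $p\ne6$ it is attained by every sequence. For $p=6$ it is attained by $a_n=n/N+\theta n^2/(2N^2)$, and also by the logarithms themselves. We prove these lower bounds in Section \ref{dirsec}.

We deduce Theorem \ref{main} from a theorem in the plane, which we state with caps of unit width. The passage from the line to the plane is a form of Maynard's transference method, recorded for exponential sums in \cite[Section 9]{FGM}.

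\begin{theorem}\label{plane}
Let $\kappa\ge1$, and let $\phi\in C^1(\R)$ satisfy $\kappa^{-1}\le\frac{\phi'(s)-\phi'(s')}{s-s'}\le\kappa$ for $s\ne s'$. Suppose that for $\nu=1,\dots,H$,
\[
\supp\widehat{F_\nu}\subset\{(\xi,\eta):|\xi-\nu|\le\kappa,\ |\eta-\phi(\xi)|\le\kappa\}.
\]
Then for $2\le p<\infty$,
\[
\Big\|\sum_\nu F_\nu\Big\|_{L^p(\R^2)}\lesssim_{p,\kappa}\Lambda_p(H)\Big(\sum_\nu\|F_\nu\|_{L^p(\R^2)}^2\Big)^{1/2}.
\]
\end{theorem}

Guth, Maldague and Wang \cite{GMW} obtained the constant $(\log H)^C$ at $p=6$ by the high-low method. Recently Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and Li and Yung \cite{LY} proved the sharp bound $(\log H)^{1/6}$ for the exponential sums $\sum_{n\le H} b_ne(nx+n^2t)$. Their arguments are $p$-adic and do not bound the real decoupling constant. The closest result to Theorem \ref{plane} is due to Du \cite{Du}. For the exact real parabola, Du proved the case $p<6$, the weak type bound in Theorem \ref{weak} below, and the bound $\log H$ at $p=6$. Theorem \ref{plane} lowers this endpoint exponent from $1$ to the optimal $1/6$. It also covers curves that are only $C^{1,1}$, which is what general sequences require.

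We now describe the proof at $p=6$. Give the $\nu$-th cap a mass $m_\nu$, roughly proportional to $\|F_\nu\|_6^2$, and say that a wave packet of amplitude $(m_\nu h)^{1/2}$ has height $h$. Packets of a single height obey a weak $L^6$ bound with no loss. Summing over the $\log H$ relevant values $\alpha$ of the function then costs exactly the logarithm we can afford. The difficulty is that $\log H$ different heights may contribute to the same $\alpha$, and the triangle inequality over heights gives only the bound of \cite{Du}.

To do better we attach two scales to each packet. The first, $j$, is where packets of its height begin to interfere to produce the value $\alpha$. The second, $l$, is the first scale at which its height is roughly the average height of the packets around it. Among packets with $j-l\sim D$, heights within a factor $2^{D/2}$ of each other can be treated as one, while heights much farther apart have almost disjoint level sets. A given packet has $j-l\sim D$ for only about $D$ values of $\alpha$, so the sum over dyadic $D$ is a geometric series.

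Several of the tools come from earlier work. We use the broad-narrow method of \cite{BG}, the high-low method of \cite{GMW} and the wave envelopes of \cite{GWZ}. Stopping at a fixed threshold to get a weak type bound without loss is the idea of \cite{DFGGL,LY}, although we need no pruning of wave packets. Flat decoupling over disjoint cones is used in \cite{CDW}. To carry out such a step without loss we use an interpolation theorem of Kislyakov and Xu \cite{KX}.

\subsection{$L^p$ estimates for short generalized Dirichlet polynomials}

The case $L=1$ of Theorem \ref{main} gives mean value estimates.

\begin{corollary}\label{poly}
Let $\{a_n\}_{n=1}^H$ be a short generalized Dirichlet sequence. For $2\le p<\infty$ and every interval $B$ of length $T\ge N^2/\theta$,
\[
\Big\|\sum_{n=1}^Hb_ne(a_nt)\Big\|_{L^p(B)}\lesssim_p\Lambda_p(H)\,T^{1/p}\|b_n\|_{\ell^2}.
\]
Moreover, the inequality $|n_1n_2n_3-n_4n_5n_6|\le N$ has $\mc O(N^{3/2}\log N)$ solutions in integers $N<n_i\le N+N^{1/2}$.
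\end{corollary}

The count in \cite{FGM} is $\mc O_\e(N^{3/2+\e})$. We also remove the factor $N^\e$ from the inequality of \cite{FGM} for sequences with $N$ terms when $p<6$; see Corollary \ref{long}. We do not address the small cap theorem of \cite{FGM} or Montgomery's conjecture.

The paper is organized as follows. Section \ref{wpsec} sets up wave packets and envelopes, and Section \ref{bilsec} proves bilinear estimates. Section \ref{decsec} reduces Theorem \ref{plane} to Proposition \ref{endpoint}. Section \ref{hlsec} contains two high-low estimates, which we combine in Section \ref{proofsec} to prove that proposition. In Section \ref{dirsec} we return to sequences.

\vspace{3mm}
\noindent{\bf Notation.} We write $e(t)=e^{2\pi it}$. The relation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. Constants may depend on $\kappa$ and on any subscripts. $B_R(z)$ is a disc, and $M_{HL}$ is the Hardy--Littlewood maximal operator. We put $K=\lceil\log_2H\rceil+C_*$, where $C_*$ is a large integer depending on $\kappa$.

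\section{Wave packets and envelopes}\label{wpsec}

Until Section \ref{dirsec} we work in the plane, with $\phi$ and $H$ fixed and $z=(x,t)$. The symbol $f_\nu$ denotes an $L^2$ function with Fourier support in
\[
\Gamma_\nu=\{|\xi-\nu|\le1/8,\ |\eta-\phi(\xi)|\le1\}.
\]
An \emph{arc} is a set $\sigma$ of consecutive indices in $\{1,\dots,H\}$. We write $\sigma^*=[\min\sigma-\frac12,\max\sigma+\frac12]$, $f_\sigma=\sum_{\nu\in\sigma}f_\nu$ and $f=\sum_\nu f_\nu$.

\subsection{Partitions by mass}

Let $m_\nu\ge0$ be masses with $\sum m_\nu\le1$, and let $n\ge1$. Lay half-open intervals of lengths $m_1,m_2,\dots$ end to end, starting at $0$. Mark $\nu$ if its interval contains a positive multiple of $1/n$. Let $\mc P(n)$ be the partition into marked singletons and maximal arcs of unmarked indices. It has at most $3n$ arcs, and each is a singleton or has mass $m(\sigma)\le1/n$. The partition $\mc P(1)$ is trivial, and $\mc P(2n)$ refines $\mc P(n)$.

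An arc of $\mc P(2^k)$ has \emph{generation} $k$. It is \emph{light} if its mass is at most $2^{-k}$. A light arc of generation $k$ contains at most $3\cdot2^{k'-k}$ arcs of generation $k'\ge k$.

\subsection{Wave packets}

A \emph{tube} is a triple $T=(\nu,a,b)$ with $a,b\in\Z$. Its direction is $\nu$ and its mass is $m_T=m_\nu$. We write $m(\Sb)=\sum_{T\in\Sb}m_T$ for a set of tubes $\Sb$, and
\[
y_T=x+\phi'(\nu)(t-b)-a,\qquad w_T=(1+|t-b|+|y_T|)^{-1}.
\]
Suppose each tube in a finite set $\Sb$ has a \emph{height} $h_T>0$. For $A\ge10$, an \emph{$A$-sum over $\Sb$} is a function $f=\sum_{T\in\Sb}f_T$ such that, for $T$ in direction $\nu$,
\begin{equation}\label{packet}
\supp\widehat{f_T}\subset\Gamma_\nu,\qquad|f_T|\le(m_Th_T)^{1/2}w_T^A.
\end{equation}
The sum of $w_T^3$ over all tubes in one direction is bounded. So by the Cauchy--Schwarz inequality,
\begin{equation}\label{basic}
|f_\nu|^2\lesssim m_\nu\sum_{T=(\nu,a,b)\in\Sb}h_Tw_T^{10},\qquad
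\|f_\nu\|_\infty^2\lesssim m_\nu\max_{\Sb}h_T,\qquad
\sum_\nu\|f_\nu\|_2^2\lesssim\sum_{\Sb}m_Th_T.
\end{equation}

\begin{lemma}[Wave packet decomposition]\label{wp}
There is $c_0=c_0(\kappa)>0$ with the following property. Let $m_\nu>0$ and $2\le p<\infty$. Suppose $F_\nu\in L^p$ has Fourier support in $\{|\xi-\nu|\le c_0,\ |\eta-\phi(\xi)|\le c_0\}$. Then $\sum_\nu F_\nu=\sum_Tf_T$ pointwise, where the $f_T$ satisfy \eqref{packet} with $A=18$ and $h_T\in2^\Z$, and
\[
\sum_Tm_Th_T^{p/2}\lesssim_p\sum_\nu m_\nu^{1-p/2}\|F_\nu\|_p^p.
\]
\end{lemma}

\begin{proof}
Take a Schwartz function $\psi$ with $\supp\widehat\psi\subset[-c_0,c_0]$ and $\widehat\psi(0)=1$, so that its integer translates sum to $1$. Put $f_T=\psi(y_T)\psi(t-b)F_\nu$, omitting zero terms. The support condition holds if $c_0$ is small. Let $h_T$ be the least power of two for which \eqref{packet} holds. The Fourier support of $F_\nu$ lies in a parallelogram of bounded size in the coordinates dual to $(y_T,t)$. So the locally constant property gives
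\[
(m_Th_T)^{p/2}\lesssim_p\sup|F_\nu|^pw_T^{10}\lesssim_p\int|F_\nu|^pw_T^{10}.
\]
Now sum over $T$.
\end{proof}

\subsection{Envelopes}

For an arc $\sigma$, let $\ell=\ell_\sigma$ be the least power of two with $\ell\ge\#\sigma$. An \emph{envelope} over $\sigma$ is a set of tubes of the form
\[
B=\{(\nu,a,b):\nu\in\sigma,\ i\ell\le a<(i+1)\ell\},\qquad i,b\in\Z.
\]
Thus $m(B)=m(\sigma)\ell$, and an envelope over a singleton is one tube. The envelopes over the arcs of generation $k$ partition the set of all tubes, and these partitions are nested in $k$.

Let $T_B=(\min\sigma,i\ell,b)$ and $w_B=(1+|t-b|+|y_{T_B}|/\ell)^{-1}$. Since $\phi'$ varies by $\mc O(\ell)$ on $\sigma^*$,
\begin{equation}\label{env}
w_B^{-1}\sim1+|t-b|+|y_T|/\ell\quad\text{for }T\in B,\qquad\sum_{B\text{ over }\sigma}w_B^3\lesssim1.
\end{equation}

\section{Bilinear restriction-type estimates}\label{bilsec}

Arcs of equal mass can have very different lengths, so we use a one-sided notion of transversality. We call two arcs $I,J$ \emph{separated} if $d=\operatorname{dist}(I^*,J^*)$ is at least the length of the shorter of $I^*,J^*$. In particular $d\ge1$.

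\begin{lemma}[Broad-narrow decomposition]\label{bn}
If $f=\sum_If_I$ over at most $q$ disjoint arcs $I$, then
\[
\{|f|>\alpha\}\subset\bigcup_I\{|f_I|>\alpha/4\}\ \cup\bigcup_{I,J\text{ separated}}\{\min(|f_I|,|f_J|)>\alpha/(4q)\}.
\]
\end{lemma}

\begin{proof}
Suppose $|f(z)|>\alpha$, and call $I$ significant if $|f_I(z)|>\alpha/(4q)$. If at most three arcs are significant, one of them has $|f_I(z)|>\alpha/4$. Otherwise let $I$ be a shortest significant arc. Two others lie on the same side of $I$, and the farther one is separated from $I$.
\end{proof}

Let $I,J$ be separated, with $I$ the shorter, and let $\xi_0$ be the endpoint of $J^*$ nearest to $I$. We change frequency variables by
\[
(\xi,\eta)\mapsto\Big(\pm\frac{\xi-\xi_0}d,\ \frac{\eta-\phi(\xi_0)-\phi'(\xi_0)(\xi-\xi_0)}{d^2}\Big),
\]
choosing the sign so that $I^*$ goes into $[-2,-1]$ and $J^*$ into $[0,\infty)$. The new graph satisfies the same hypothesis as $\phi$ and has slope $0$ at $0$. The caps lie within $d^{-2}$ of it, and their projections to the $\xi$-axis are $3/(4d)$ apart. In physical space this is a modulation and a linear map, which multiplies all measures by one constant. Whenever a separated pair is under discussion, discs and convolutions refer to these coordinates.

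Fix an even function $\varphi\sim(1+|z|)^{-5}$ with $\supp\widehat\varphi\subset B_{1/4}(0)$ and $\int\varphi^2=1$. Put
\[
\omega_R(z)=R^{-2}\varphi(z/R)^2,\qquad\mc Mu=\sup_{0<R\le d}u*\omega_R.
\]

\begin{lemma}\label{bil}
Let $F_1,F_2$ be sums of functions with Fourier supports in the rescaled caps. Suppose their Fourier supports lie over two intervals at distance at least $1/4$, one of which is contained in $[-3,3]$. Then for $0<R\le d$,
\[
\int_{B_{5R}(z)}|F_1F_2|^2\lesssim R^2\,(|F_1|^2*\omega_R)(z)\,(|F_2|^2*\omega_R)(z).
\]
\end{lemma}

\begin{proof}
The function $\tilde F_i=F_i\,\varphi((\cdot-z)/R)$ has Fourier support in the $2/R$-neighborhood $\mc N_i$ of the graph over the $i$-th interval. A chord of the first graph and a chord of the second have slopes differing by $\gtrsim1$, and one of these slopes is bounded. So the chords make an angle $\gtrsim1$, and $|\mc N_1\cap(\zeta-\mc N_2)|\lesssim R^{-2}$ for every $\zeta$. By Plancherel's theorem and the Cauchy--Schwarz inequality, $\|\tilde F_1\tilde F_2\|_2^2\lesssim R^{-2}\|\tilde F_1\|_2^2\|\tilde F_2\|_2^2$.
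\end{proof}

The next proposition controls the broad level set by the part of one square function that exceeds a fixed threshold.

\begin{proposition}\label{stop}
There is a constant $C_0$ with the following property. Let $I,J$ be separated. Suppose $f_I$ and $f_J$ are sums of functions $f_\sigma$ over disjoint subarcs $\sigma$, at most $n$ in all. If $G=\sum_\sigma|f_\sigma|^2\le u+v$ with $u,v\ge0$, then
\[
\beta^4\,\big|\{\min(|f_I|,|f_J|)>\beta,\ \mc Mu\le\beta^2/(C_0n)\}\big|\lesssim\|v\|_2^2.
\]
\end{proposition}

\begin{proof}
Let $U$ be this set, let $z\in U$, and put $\tau=2\beta^2/(C_0n)$. By the Cauchy--Schwarz inequality $G(z)\ge\beta^2/n>\tau$. If $G*\omega_d(z)\ge\tau$, take $R=d$. Otherwise, by continuity, take $R<d$ with $G*\omega_R(z)=\tau$. In both cases $u*\omega_R(z)\le\tau/2$, so
\begin{equation}\label{stop1}
G*\omega_R(z)\le2v*\omega_R(z)\lesssim\inf_{B_R(z)}M_{HL}v.
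\end{equation}

Call $\sigma$ short if the graph over $\sigma^*$ has diameter less than $1/R$, and long otherwise. If $R=d$, every arc is long. If $R<d$, the locally constant property gives $|f_\sigma|^2\lesssim|f_\sigma|^2*\omega_R(z)$ on $B_{5R}(z)$ for each short arc. On that disc the short arcs therefore contribute $\mc O((n\tau)^{1/2})$ to $f_I$ and to $f_J$. This is at most $\beta/2$ if $C_0$ is large.

Let $F_I,F_J$ be the sums over the long arcs. A convex curve has length $\mc O(1/R)$ inside a disc of radius $3/R$, so the $2/R$-neighborhoods of the graphs over the long arcs have bounded overlap. By Plancherel's theorem, $|F_I|^2*\omega_R(z)$ and $|F_J|^2*\omega_R(z)$ are $\lesssim G*\omega_R(z)$. Lemma \ref{bil} and \eqref{stop1} now give
\[
\beta^4|U\cap B_{5R}(z)|\lesssim\int_{B_{5R}(z)}|F_IF_J|^2\lesssim\int_{B_R(z)}(M_{HL}v)^2.
\]
The Vitali covering lemma and the maximal theorem finish the proof.
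\end{proof}

\begin{proposition}\label{pair}
Let $I,J$ be separated, and put $g=\sum_{\nu\in I\cup J}|f_\nu|^2$ and $V=\int g$. Suppose $\sum_\nu\|f_\nu\|_\infty^2\le r$ and $g\le u+v$ with $u,v\ge0$. Then for all $\beta,\rho>0$,
\[
\beta^6\,\big|\{\min(|f_I|,|f_J|)>\beta,\ \mc Mu\le\rho\}\big|\lesssim\rho(r+\rho)V+\beta^2\|v\|_2^2.
\]
\end{proposition}

\begin{proof}
Let $n=\beta^2/(6C_0\rho)$. If $n<1$, use $\|f_I\|_2^2\le V$. Otherwise form $\mc P(n)$ with the masses $\|f_\nu\|_\infty^2/r$ and intersect its arcs with $I$ and $J$. This gives at most $6n$ arcs $\sigma$, and
\[
G-g=\sum_\sigma\ \sum_{\nu\ne\nu'\in\sigma}f_\nu\overline{f_{\nu'}}.
\]
The sets $\Gamma_\nu-\Gamma_{\nu'}$ with $\nu\ne\nu'$ have bounded overlap. Indeed, in the original coordinates the first coordinate $s$ of a point determines $\nu-\nu'$, and $|s|\ge3/4$. The second then determines $\nu$ up to $\mc O(1)$, because $\phi(\xi)-\phi(\xi-s)$ is monotone in $\xi$ with derivative $\gtrsim1$ in absolute value. Only arcs of mass at most $1/n$ contribute to $G-g$, so
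\[
\|G-g\|_2^2\lesssim\sum_\sigma\sum_{\nu\ne\nu'\in\sigma}\int|f_\nu|^2|f_{\nu'}|^2\le rV/n.
\]
Apply Proposition \ref{stop} with $v+|G-g|$ in place of $v$.
\end{proof}

\section{Decoupling for the canonical partition}\label{decsec}

We begin with the weak type bound. For the parabola it is \cite[Theorem 1.2]{Du}.

\begin{theorem}\label{weak}
For every $\alpha>0$,
\[
\alpha^6|\{|f|>\alpha\}|\lesssim\Big(\sum_\nu\|f_\nu\|_\infty^2\Big)^2\sum_\nu\|f_\nu\|_2^2.
\]
\end{theorem}

\begin{proof}
Let $W$ be the best constant for our fixed $\phi$ and $H$. It is finite by the trivial $L^2$ and $L^\infty$ bounds. Normalize so that the masses $m_\nu=\|f_\nu\|_\infty^2$ sum to $1$, and apply Lemma \ref{bn} to $\mc P(100)$. An arc $I$ of mass at most $1/100$ satisfies
\[
\alpha^6|\{|f_I|>\alpha/4\}|\le4^6\cdot10^{-4}\,W\sum_{\nu\in I}\|f_\nu\|_2^2.
\]
For a singleton we use $\|f_\nu\|_6^6\le\|f_\nu\|_2^2$. For each separated pair we use Proposition \ref{pair} with $u=g$, $v=0$ and $\rho=r=1$. Altogether $W\le W/2+C$.
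\end{proof}

The endpoint will follow from the next proposition, which we prove in Section \ref{proofsec}.

\begin{proposition}\label{endpoint}
Suppose $\sum m_\nu=1$ and $m_\nu\ge1/(2H)$ for all $\nu$. Let $f$ be an $18$-sum over a finite set of tubes $\T$ with heights in $2^\Z$. Then
\[
\int|f|^6\lesssim K\sum_{T\in\T}m_Th_T^3.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{plane} assuming Proposition \ref{endpoint}]
Split the indices into residue classes modulo an integer $q\ge\kappa/c_0$, and rescale each class by $(\xi,\eta)\mapsto(\xi/q,\eta/q^2)$ after a translation. This preserves the hypothesis on $\phi$, so we may assume the support condition of Lemma \ref{wp}.

Normalize $\sum\|F_\nu\|_p^2=1$ and put $m_\nu=\frac12(\|F_\nu\|_p^2+1/H)$. Lemma \ref{wp} gives packets with $\sum_Tm_Th_T^{p/2}\lesssim_p1$. By Fatou's lemma it is enough to bound finite sums of them. For $p=6$ this is Proposition \ref{endpoint}, and for $p=2$ it is \eqref{basic}.

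For the other exponents, consider the operator $S(c)=\sum_Tc_Th_T^{-1/2}f_T$ on sequences indexed by tubes, with the measure $m$. If $|c|\le1_{\Sb}$, then $S(c)$ is an $18$-sum over $\Sb$ with heights $1$. So \eqref{basic} and Theorem \ref{weak} give
\[
\|S(c)\|_2^2\lesssim m(\Sb),\qquad\|S(c)\|_{6,\infty}^6\lesssim m(\Sb),\qquad\|S(c)\|_\infty\lesssim H^{1/2}.
\]
By the Marcinkiewicz theorem for restricted weak types, $S$ has norm $\lesssim_p\Lambda_p(H)$ on $L^p$ for $2<p<6$ and for $6<p<\infty$. Take $c_T=h_T^{1/2}$.
\end{proof}

\section{High-low frequency decomposition for the square function}\label{hlsec}

\subsection{Sparse sets of tubes}

Let $0<\rho<1$ and $n\ge1/\rho$. We call $\Sb$ \emph{$(\rho,n)$-sparse} if its directions are covered by disjoint arcs of mass at most $1/n$ such that $m(\Sb\cap B)\le\rho\,m(B)$ for every envelope $B$ over these arcs. In this subsection $f$ is a $10$-sum over such a set, and all heights equal $1$.

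\begin{lemma}[High-low lemma]\label{hl}
There is a function $g^h$ with
\[
\sum_\nu|f_\nu|^2\le C\rho+|g^h|,\qquad\|g^h\|_2^2\lesssim K\,m(\Sb)/n.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a Schwartz function on $\R$ with $\widehat\chi=1$ on $[-1,1]$. For each of the given arcs $\sigma$, put $g_\sigma=\sum_{\nu\in\sigma}|f_\nu|^2$ and $\ell=\ell_\sigma$. Let $\bar g_\sigma$ be the convolution of $g_\sigma$ with $\ell^{-1}\chi(x/\ell)$ in the variable $x$. For $T\in B$, \eqref{env} shows that the same convolution of $w_T^{10}$ with $\ell^{-1}|\chi(x/\ell)|$ is $\lesssim\ell^{-1}w_B^3$. By \eqref{basic},
\[
|\bar g_\sigma|\lesssim\sum_B\ell^{-1}m(\Sb\cap B)w_B^3\lesssim\rho\,m(\sigma).
\]
Put $g^h=\sum_\sigma(g_\sigma-\bar g_\sigma)$. The Fourier support of $|f_\nu|^2$ lies in $\{|\eta-\phi'(\nu)\xi|\lesssim1\}$. So on the Fourier support of $g_\sigma-\bar g_\sigma$ we have $|\xi|\ge1/\ell$, and $\eta/\xi$ is within $\mc O(\ell)$ of $\phi'(\sigma^*)$. For each of the at most $K$ values of $\ell$ these sets have bounded overlap. Hence
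\[
\|g^h\|_2^2\lesssim K\sum_\sigma\|g_\sigma\|_\infty\|g_\sigma\|_1\lesssim K\,m(\Sb)/n.\qedhere
\]
\end{proof}

Sparseness improves Theorem \ref{weak} when $\alpha^2$ is much smaller than $n$. For larger $\alpha$ it still improves the bound on the set where a second function, with much smaller packets, is also large.

\begin{proposition}\label{sparse}
We have
\begin{equation}\label{sparse1}
\alpha^6|\{|f|>\alpha\}|\lesssim\big(\rho^{1/5}+K\rho^{-1}\alpha^2/n\big)\,m(\Sb).
\end{equation}
If $f'=\sum f'_\nu$ with $\supp\widehat{f'_\nu}\subset\Gamma_\nu$ and $\sum\|f'_\nu\|_\infty^2\le r$, then
\begin{equation}\label{sparse2}
\alpha^6|\{|f|>\alpha,\ |f'|>\alpha\}|\lesssim K^7\big(\rho^{1/5}+\rho^{-3}r\alpha^2/n\big)\,m(\Sb).
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{bn} to $f$ and $\mc P(q)$, with $q=\rho^{-1/10}$. Each direction of $\Sb$ has mass at most $1/n\le1/q$, so every arc $I$ with $f_I\ne0$ has mass at most $1/q$. By Theorem \ref{weak} the narrow terms contribute $\mc O(q^{-2}m(\Sb))$ to either left side. There remain $\mc O(q^2)$ separated pairs, at level $\beta=\alpha/(12q)$. For each of them, Proposition \ref{pair} with $u=C\rho$ and $v=|g^h|$ gives
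\[
\beta^6|\{\min(|f_I|,|f_J|)>\beta\}|\lesssim(\rho+K\beta^2/n)\,m(\Sb).
\]
Since $q^{-2}=q^8\rho=\rho^{1/5}$, this proves \eqref{sparse1}.

For \eqref{sparse2}, cut the longer arc of each pair into at most $K$ pieces, at distances $d,2d,4d,\dots$ from the shorter arc. We are left with $\mc O(q^2K)$ pairs $(I,J)$, at a level $\beta\sim\alpha/(qK)$, in which both lengths are at most the distance. Fix one and use its coordinates, so that $I^*\subset[-2,-1]$ and $J^*\subset[0,1]$. Let
\[
X=\{|g^h|*\omega_d>\rho\}.
\]
The caps in $I\cup J$ now have diameter $\mc O(1/d)$. So $g=\sum_{I\cup J}|f_\nu|^2$ satisfies $g\lesssim g*\omega_d$, and hence $\mc Mg\lesssim g*\omega_d$. Off $X$ this is $\mc O(\rho)$. Proposition \ref{pair} with $u=g$ and $v=0$ gives
\begin{equation}\label{offX}
\beta^6|\{\min(|f_I|,|f_J|)>\beta\}\setminus X|\lesssim\rho\,m(\Sb).
\end{equation}

Cover $X$ by discs $B_{5d}(z)$ with $z\in X$ and the $B_d(z)$ disjoint. Since $M_{HL}g^h\gtrsim\rho$ on $B_d(z)$, these discs have total area $\lesssim\rho^{-2}Km(\Sb)/n$. Split $f'$ into three parts, according to whether the rescaled index lies in $[-\frac52,-\frac12]$, to its left, or to its right. Lemma \ref{bil} applies to the first part together with $f_J$, and to each of the others together with $f_I$. Convolution with $\omega_d$ kills all cross terms between different caps. Therefore
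\[
\int_{B_{5d}(z)}\min(|f_I|,|f_J|)^2|f'|^2\lesssim d^2r.
\]
Summing over the discs,
\[
\beta^2\alpha^2|\{\min(|f_I|,|f_J|)>\beta,\ |f'|>\alpha\}\cap X|\lesssim r\rho^{-2}Km(\Sb)/n.
\]
Add this bound and \eqref{offX} over all pairs to get \eqref{sparse2}.
\end{proof}

\subsection{Passing to shorter arcs}

Let $H^p$ be the space of $L^p$ functions on $(\R/\Z)^2$ whose Fourier coefficients vanish outside the closed first quadrant. Kislyakov and Xu \cite{KX} proved that the couple $(H^2,H^\infty)$ is $K$-closed in $(L^2,L^\infty)$. This means that there is an absolute constant $C$ with the following property. If $F\in H^2$ and $F=u+v$ with $u\in L^2$ and $v\in L^\infty$, then $F=U+V$ with $U\in H^2$, $V\in H^\infty$, $\|U\|_2\le C\|u\|_2$ and $\|V\|_\infty\le C\|v\|_\infty$.

\begin{lemma}\label{kx}
Let $F$ be continuous on $\R^2$ and $\mc O(|z|^{-3})$ at infinity, with Fourier support in a closed sector of angle less than $\pi$. For every $\mu>0$ we can write $F=U+V$, where $U$ has Fourier support in the same sector and
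\[
\|V\|_\infty\le C\mu,\qquad\|U\|_2\le C\|(|F|-\mu)_+\|_2.
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
By a linear change of variables the sector is the first quadrant. Let $F_P$ be the periodization of $F$ over $P\Z^2$. For large $P$ we have $|F_P-F|\le\mu$ on $Q_P=[-P/2,P/2]^2$. The theorem above gives $F_P=U_P+V_P$, with both terms having frequencies in the quadrant, $|V_P|\le2C\mu$ and $\|U_P\|_{L^2(Q_P)}\le C\|(|F|-\mu)_+\|_2$. Let $V$ be a weak-$*$ limit of the $V_P$ along a sequence $P\to\infty$, and put $U=F-V$.
\end{proof}

To measure the weak $L^6$ norm near a given level $\lambda$, we define
\[
[F]_\lambda=\sup_{\beta>0}\ \min(\beta/\lambda,\lambda/\beta)^{1/2}\,\beta^6|\{|F|>\beta\}|.
\]
Multiplying $F$ by a constant changes this by a bounded factor, and
\begin{equation}\label{shift}
[F]_\lambda\le\max(\lambda/\lambda',\lambda'/\lambda)^{1/2}[F]_{\lambda'}.
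\end{equation}

\begin{proposition}\label{top}
There is a constant $C_1$ with the following property. Let $f=\sum_\sigma f_\sigma$ over at most $n$ disjoint arcs. Suppose the $f_\nu$ are $\mc O(|z|^{-3})$ at infinity and $\sum\|f_\nu\|_\infty^2\le r$. If $\alpha^2\ge C_1nr$, then
\[
\alpha^6|\{|f|>\alpha\}|\lesssim n^2\sum_\sigma[f_\sigma]_{\alpha/n}.
\]
\end{proposition}

\begin{proof}
Let $\lambda=\alpha/n$ and $\Phi_\lambda(y)=\min(\lambda y^5,y^7/\lambda)$. A dyadic decomposition gives $\int\Phi_\lambda(|F|)\lesssim[F]_\lambda$. By \eqref{shift} we may assume that $n$ is a power of $q=2^{11}$. We prove by induction on $n$ that, for a suitable constant $W$,
\begin{equation}\label{topind}
\alpha^6|\{|f|>\alpha\}|\le Wn^2\sum_\sigma\int\Phi_\lambda(|f_\sigma|).
\end{equation}
For $n=1$ this is Chebyshev's inequality.

For $n>1$, gather the arcs into at most $q$ consecutive groups of at most $n/q$ arcs, and apply Lemma \ref{bn} to the groups. The induction hypothesis applies to each group at level $\alpha/4$. Since $\Phi_{q\lambda/4}\le(q/4)\Phi_\lambda$, the narrow terms contribute at most $4^5/q=1/2$ times the right side of \eqref{topind}.

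Now fix a separated pair of groups, and let $\beta=\alpha/(4q)$. For each $\sigma$ in them put
\[
F_\sigma=\sum_{\nu>\nu'\in\sigma}f_\nu\overline{f_{\nu'}},\qquad\text{so that}\qquad|f_\sigma|^2=\sum_{\nu\in\sigma}|f_\nu|^2+2\operatorname{Re}F_\sigma.
\]
In the original coordinates, $F_\sigma$ has Fourier support in the sector where $\xi\ge0$ and $\eta/\xi$ is within $\mc O(1)$ of $\phi'(\sigma^*)$. These sectors have bounded overlap. Also $F_\sigma$ is the image of $|f_\sigma|^2$ under the multiplier $1_{\{\xi>1/2\}}$, which is bounded on $L^2$ and $L^4$. Split $|f_\sigma|^2$ at height $\lambda^2$, and use the $L^2$ bound on the large part and the $L^4$ bound on the small part. For any $\e>0$ this gives
\[
\int(|F_\sigma|-\e\lambda^2)_+^2\lesssim_\e\int\min(|f_\sigma|^4,\lambda^{-4}|f_\sigma|^8)\le\lambda^{-2}\int\Phi_\lambda(|f_\sigma|).
\]
Write $F_\sigma=U_\sigma+V_\sigma$ by Lemma \ref{kx} with $\mu=\e\lambda^2$. Then
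\[
\sum_\sigma|f_\sigma|^2\le\big(r+2C\e\alpha^2/n\big)+2\Big|\sum_\sigma U_\sigma\Big|.
\]
Fix $\e$ small and $C_1$ large, so that the first term is at most $\beta^2/(C_0n)$. Proposition \ref{stop} and the bounded overlap of the sectors give
\[
\alpha^4|\{\min(|f_I|,|f_J|)>\beta\}|\lesssim\sum_\sigma\|U_\sigma\|_2^2\lesssim\lambda^{-2}\sum_\sigma\int\Phi_\lambda(|f_\sigma|).
\]
The constant here does not depend on $W$, and there are at most $q^2$ pairs. So the induction closes if $W$ is large.
\end{proof}

\section{Proof of Proposition \ref{endpoint}}\label{proofsec}

For $\Sb\subset\T$ write $E(\Sb)=\sum_{T\in\Sb}m_Th_T^3$, and put $E=E(\T)$. Let $M=\lceil(\log K)^2\rceil$. We will use repeatedly that $K^C2^{-cM}\lesssim_{C,c}1$.

\subsection{The two scales of a tube}

Set $h_T=0$ for $T\notin\T$. For $k\ge0$, let $B$ be the envelope of generation $k$ containing $T$, and define
\[
\bar h_k(T)=\frac1{m(B)}\sum_{T'\in B}m_{T'}h_{T'},\qquad h_k^*(T)=\max_{0\le i\le k}\bar h_i(T),\qquad h^*(T)=\sup_k\bar h_k(T).
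\]
Both $\bar h_k$ and $h_k^*$ are constant on $B$. Since $m_\nu>2^{-K}$, all arcs of generation $k\ge K$ are singletons, and then $\bar h_k(T)=h_T$. The $\bar h_k$ form a martingale, so Doob's inequality gives
\begin{equation}\label{doob}
\sum_Tm_Th^*(T)^3\lesssim E.
\end{equation}

Fix $\alpha$ with $\alpha^2\in2^\Z$. For $T\in\T$ define
\[
j(T)=\log_2(\alpha^2/h_T),\qquad l(T)=\min\{k\ge0:\bar h_k(T)\ge2^{-M}h_T\}.
\]
Note that $l(T)$ does not depend on $\alpha$, while $j(T)$ takes each integer value once as $\alpha$ varies.

A \emph{jump} of $T$ is a generation $k>l(T)$ at which $\lfloor\log_2\min(h_k^*(T),h_T)\rfloor$ increases. A tube has at most $M$ jumps. We call $T$ \emph{irregular} for $\alpha$ if it has a jump within $5M$ of $j(T)$, and \emph{regular} otherwise. Each tube is irregular for only $\mc O(M^2)$ values of $\alpha$.

\subsection{Treating many heights as one}

Suppose that the directions of $\Sb\subset\T$ lie in one light arc of generation $k$. Define
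\[
Q_k^A(\Sb)=4^k\sup_F\,[F]_{2^{-k}\alpha},
\]
where $F$ runs over all $A$-sums over $\Sb$. We record three estimates for such sets $\Sb$.

First, if $\Sb=\bigsqcup\Sb_i$ and $\sum\e_i\le1$, a union bound gives
\begin{equation}\label{union}
Q_k^A(\Sb)\le\sum_i\e_i^{-7}Q_k^A(\Sb_i).
\end{equation}

Second, let $F$ be a $10$-sum over $\Sb$, and suppose $\Sb$ has at most $s$ distinct heights. Apply Theorem \ref{weak} and \eqref{basic}, either to $F$ or to each height separately. This gives
\begin{equation}\label{crude}
4^k\sup_\beta\beta^6|\{|F|>\beta\}|\lesssim\min\Big((\max_{\Sb}h_T)^2\sum_{\Sb}m_Th_T,\ s^6E(\Sb)\Big).
\end{equation}

Third, suppose all tubes of $\Sb$ have the same height $h$ and satisfy $\bar h_{k'}(T)\le\rho h$, where $\rho<1$ and $2^{k'-k}\ge1/\rho$. The arcs of generation $k'$ containing directions of $\Sb$ are not singletons, so they are light. Hence $\Sb$ is $(\rho,2^{k'-k})$-sparse for the masses $2^km_\nu$ on the given arc. Applying \eqref{sparse1} to $(2^{-k}h)^{-1/2}F$ gives
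\begin{equation}\label{gain}
4^k(2^{-k}\beta)^6|\{|F|>2^{-k}\beta\}|\lesssim\Big(\rho^{1/5}+\frac{K\beta^2}{\rho\,2^{k'}h}\Big)E(\Sb).
\end{equation}

The next lemma separates the envelopes of a later generation at the cost of a constant.

\begin{lemma}\label{descent}
Let the directions of $\Sb$ lie in one light arc of generation $k$. Suppose $k'\ge k$ and $k'+M\le j(T)\le K$ for all $T\in\Sb$. Then for $A\in\{10,14\}$,
\[
Q_k^{A+4}(\Sb)\lesssim E(\Sb)+\sum_BQ_{k'}^A(\Sb\cap B),
\]
where $B$ runs over the envelopes over light arcs of generation $k'$.
\end{lemma}

\begin{proof}
Let $F$ be an $(A+4)$-sum over $\Sb$. It is a sum of functions $F_\sigma$ over at most $n=3\cdot2^{k'-k}$ arcs of generation $k'$. By \eqref{basic}, $r=\sum\|F_\nu\|_\infty^2$ satisfies
\[
nr\lesssim2^{k'-2k}\max_{\Sb}h_T\le2^{-M}(2^{-k}\alpha)^2.
\]
Consider a level $\beta$ in the definition of $[F]_{2^{-k}\alpha}$. If $\beta^2\le4C_1nr$, its weight is $\mc O(2^{-M/4})$. By \eqref{crude} its contribution to $4^k[F]_{2^{-k}\alpha}$ is $\lesssim2^{-M/4}K^6E(\Sb)\lesssim E(\Sb)$.

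Suppose $\beta^2>4C_1nr$. The arcs that are not light are singletons, so together they contribute at most $(nr)^{1/2}\le\beta/2$ to $|F|$. Apply Proposition \ref{top} to the light arcs at level $\beta/2$, and use \eqref{shift}. The contribution of $\beta$ is then
\[
\lesssim4^{k'}\sum_{\sigma\text{ light}}[F_\sigma]_{2^{-k'}\alpha}.
\]

Finally write $F_\sigma=\sum_BF_B$ over the envelopes over $\sigma$. Let $P_B$ be the polynomial $(1+(t-b)^2+y_{T_B}^2/\ell_\sigma^2)^2\sim w_B^{-4}$. Multiplication by $P_B$ does not enlarge Fourier supports. By \eqref{env}, $P_BF_B$ is a bounded multiple of an $A$-sum over $\Sb\cap B$, and $\sum_BP_B^{-1}\lesssim1$. Hence $|F_\sigma|\lesssim\max_B|P_BF_B|$, and so $[F_\sigma]_\lambda\lesssim\sum_B[P_BF_B]_\lambda$ for every $\lambda$.
\end{proof}

In the following proposition the number of heights in $\Sb$ may be comparable to $K$, but it does not enter the bound.

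\begin{proposition}\label{window}
Let $\Sb\subset\T$. Suppose there is $k_0\ge0$ such that $l(T)\le k_0$ and $k_0+M\le j(T)\le K$ for all $T\in\Sb$. Then
\[
Q_0^{18}(\Sb)\lesssim\sum_{T\in\Sb}m_Th^*(T)^3+M^6E(\{T\in\Sb:T\text{ irregular}\}).
\]
\end{proposition}

\begin{proof}
The right side is additive in $\Sb$ and dominates $E(\Sb)$. By Lemma \ref{descent} it is enough to prove the same bound for $Q_{k_0}^{14}(\Sb)$ when $\Sb$ lies in one envelope of generation $k_0$ over a light arc. Let $\eta_0$ be the value of $h_{k_0}^*$ on this envelope. Since $l(T)\le k_0$, all heights are at most $2^M\eta_0$. The tubes with $h_T\le\eta_0$ contribute $\lesssim\sum m_Th^*(T)^3$, by the first bound in \eqref{crude}. By \eqref{union} we may discard them.

At most $M$ consecutive heights remain. Let $k_1=\min_{\Sb}j(T)-M$, so that
\[
k_1\ge k_0,\qquad k_1+M\le j(T)<k_1+2M\quad\text{for }T\in\Sb.
\]
Apply Lemma \ref{descent} again. It is now enough to bound $Q_{k_1}^{10}(\Sb)$ when $\Sb$ lies in one envelope of generation $k_1$ over a light arc. Let $\eta_1\ge\eta_0$ be the value of $h_{k_1}^*$ there. The tubes with $h_T\le2\eta_1$ are handled by the first bound in \eqref{crude}. The irregular tubes are handled by the second, with $s=M$.

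Let $\Sb_h$ be the set of regular tubes of a given height $h>2\eta_1$. Put $j=\log_2(\alpha^2/h)$ and $\rho=2\eta_1/h$, so that $2^{-M}<\rho<1$. These tubes have no jump in $(k_1,j+5M]$, and therefore $\bar h_{j+5M}(T)\le2\eta_1=\rho h$. We use \eqref{gain} with $k=k_1$ and $k'=j+5M$. For $\beta\le2^M\alpha$ its right side is
\[
\lesssim(\rho^{1/5}+K2^{-2M})E(\Sb_h)\lesssim\rho^{1/5}E(\Sb_h).
\]
For $\beta>2^M\alpha$ the weight of the level $2^{-k_1}\beta$ is at most $2^{-M/2}\le\rho^{1/2}$, and we use \eqref{crude} instead. Thus $Q_{k_1}^{10}(\Sb_h)\lesssim\rho^{1/5}E(\Sb_h)$. The values of $\rho$ form a geometric progression, so \eqref{union} with $\e_h=c\rho^{1/35}$ gives
\[
Q_{k_1}^{10}\Big(\bigcup_h\Sb_h\Big)\lesssim\sum_hE(\Sb_h).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{endpoint}}

We have
\[
\int|f|^6\lesssim\sum_{\alpha^2\in2^\Z}\alpha^6|\{|f|>\alpha\}|.
\]
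For each $\alpha$ we split $\T$ according to $j=j(T)$ and $l=l(T)$. We call a family of sets $Y_\alpha$ \emph{negligible} if $\sum_\alpha\alpha^6|Y_\alpha|\lesssim E$.

\vspace{2mm}\noindent{\bf Step 1. The extreme ranges.}
By \eqref{basic}, the tubes with $j>K$ contribute at most $C(H2^{-K})^{1/2}\alpha\le\alpha/10$ to $|f|$, if $C_*$ is large. The sum over the tubes with $j\le0$ exceeds $\alpha/10$ on a negligible set, by the $L^2$ bound and
\[
\sum_\alpha\alpha^4\sum_{T:\,h_T\ge\alpha^2}m_Th_T\lesssim E.
\]

From now on $1\le j\le K$. Each tube is in this range for $K$ values of $\alpha$. Consider the tubes with $j-l<-2M$. For a fixed $j$ they form a set $\Sb$ to which \eqref{gain} applies with $k=0$, $k'=j+2M$ and $\rho=2^{-M}$. So their sum $F$ satisfies
\[
\alpha^6|\{|F|>\alpha/(10K)\}|\lesssim K^72^{-M/5}E(\Sb).
\]
Summing over $j$ and $\alpha$, we see that all these tubes together contribute at most $\alpha/10$ outside a negligible set.

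\vspace{2mm}\noindent{\bf Step 2. Distant heights have almost disjoint level sets.}
Let $D_0$ be the least power of two with $D_0\ge4M$. We divide the remaining tubes into the sets
\[
\T^{D_0}=\{-2M\le j-l<2D_0\},\qquad\T^D=\{D\le j-l<2D\},
\]
where $D$ runs over the powers of two in $(D_0,K]$. For $D\ge D_0$, let $\T^D_j$ be the part of $\T^D$ with a given value of $j$. Let $f^D$ and $f^D_j$ be the corresponding parts of $f$.

Suppose $j\ge3D$ and $j'\ge j+3D$, and put $h=2^{-j}\alpha^2$. The tubes of $\T^D_j$ have $l>j-2D\ge M$. As in the derivation of \eqref{gain}, $\T^D_j$ is $(2^{-M},2^{j-2D})$-sparse. Apply \eqref{sparse2} to $h^{-1/2}f^D_j$ and $h^{-1/2}f^D_{j'}$, at level $K^{-2}2^{j/2}$ and with $r\lesssim2^{-3D}$. We get
\[
\alpha^6\big|\{|f^D_j|>K^{-2}\alpha,\ |f^D_{j'}|>K^{-2}\alpha\}\big|\lesssim K^{19}\big(2^{-M/5}+2^{3M-D}\big)E(\T^D_j).
\]
Since $D\ge4M$, the union of these sets over $D,j,j'$ is negligible.

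For $i\ge0$, let the \emph{window} $\T^{D,i}$ be the part of $\T^D$ with $iD/2\le j<(i+1)D/2$, and let $f^{D,i}$ be the corresponding part of $f$. Six windows cover the range $j<3D$. At a point outside the negligible set, the indices $j\ge3D$ with $|f^D_j|>K^{-2}\alpha$ lie in at most seven windows. At such a point,
\[
|f^D|\le13\max_i|f^{D,i}|+K^{-1}\alpha.
\]
There are at most $\log_2K$ values of $D$, and $\sum_D(D/K)^{1/10}\lesssim1$. So outside negligible sets, $|f|>\alpha$ implies $|f^{D,i}|>c(D/K)^{1/10}\alpha$ for some $D$ and $i$. By the definition of $Q_0^{18}$,
\begin{equation}\label{almost}
\int|f|^6\lesssim E+\sum_D(K/D)^{7/10}\sum_\alpha\sum_iQ_0^{18}(\T^{D,i}).
\end{equation}

\vspace{2mm}\noindent{\bf Step 3. Summing over $\alpha$.}
Since $l(T)$ does not depend on $\alpha$, a given tube belongs to $\T^D$ for only $\mc O(D)$ values of $\alpha$. A window of $\T^{D_0}$ has $\mc O(M)$ heights, so \eqref{crude} gives
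\[
\sum_\alpha\sum_iQ_0^{18}(\T^{D_0,i})\lesssim M^7E.
\]
Now let $D>D_0$, and put $k_0=(i-1)D/2$. Every tube of $\T^{D,i}$ satisfies $l\le j-D<k_0$ and $j-k_0\ge D/2\ge M$. So Proposition \ref{window} applies to each nonempty window. By \eqref{doob} and the count of irregular values of $\alpha$,
\[
\sum_\alpha\sum_iQ_0^{18}(\T^{D,i})\lesssim(D+M^8)E.
\]
Inserting these bounds in \eqref{almost}, we conclude that
\[
\int|f|^6\lesssim E\sum_{D\le K\text{ dyadic}}(K/D)^{7/10}(D+M^8)\lesssim(K+K^{7/10}M^8)E\lesssim KE.
\]
This proves Proposition \ref{endpoint}, and with it Theorem \ref{plane}. \qed

\section{Decoupling for generalized Dirichlet sequences}\label{dirsec}

We return to the setting of Theorem \ref{main}. Throughout this section $\psi$ is a real even Schwartz function such that $\widehat\psi$ is positive on $(-1,1)$ and vanishes elsewhere.

\subsection{Proof of Theorem \ref{main}}

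The proof uses the lower bound on $a_2-a_1$ but not the upper bound, and the lower bound passes to every run of consecutive terms. If $H\le12$, the triangle inequality suffices. Otherwise we split the $I_\nu$ into $\mc O(1)$ runs, each with at most $H/6$ members. So we may assume $\theta(HL)^2\le N/32$.

Put $v=a_2-a_1$ and $d_n=a_n-a_1-(n-1)v$. Then $0\le d_n\le2H^2\Delta$ and $4H^2\Delta\le v/2$. In particular the intervals $[a_n-\Delta,a_n+\Delta]$ are disjoint. A function $f\in L^p(\R)$ with Fourier support in their union is a sum of functions $f_{(n)}$, one for each interval. Define
\[
\mc Tf(x,t)=\sum_ne\big(nx-(a_n-d_n)t\big)f_{(n)}(t).
\]

\begin{lemma}[Transference]\label{transfer}
We have $\|\mc Tf\|_{L^p([0,1]\times\R)}\sim_p\|f\|_{L^p(\R)}$.
\end{lemma}

\begin{proof}
The function $\mc Tf$ is $1$-periodic in $x$, and $|\mc Tf(vt,t)|=|f(t)|$. Hence
\[
\int_\R|f|^p=\int_0^1\frac1v\sum_{k\in\Z}\Big|\mc Tf\Big(x,\frac{x+k}v\Big)\Big|^p\,dx.
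\]
For fixed $x$, the Fourier support of $\mc Tf(x,\cdot)$ lies in $[-\Delta,2H^2\Delta+\Delta]$, an interval of length at most $v/2$. By the Plancherel--P\'olya sampling theorem, the integrand is comparable to $\int_\R|\mc Tf(x,t)|^p\,dt$.
\end{proof}

Extend $d_n$ to all $n\in\Z$, making the new second differences equal to $\theta/N^2$. Let $\delta$ be the convolution of its piecewise linear interpolant with $1_{[-1/2,1/2]}$. Then $\delta''(y)$ is the second difference of $d_n$ at the integer nearest to $y$, and $\delta(n)-d_n$ is one eighth of the second difference at $n$. So $\phi(\xi)=\delta(L\xi)/\Delta$ is $C^{1,1}$ and satisfies
\[
\tfrac14\le\phi''\le4\quad\text{a.e.},\qquad|\phi(n/L)-d_n/\Delta|\le\tfrac12.
\]
For small $\e>0$, the functions $F_\nu(x,t)=\psi(\e x)\,\mc Tf_\nu(x/L,t/\Delta)$ therefore satisfy the hypothesis of Theorem \ref{plane} with $\kappa=4$. Apply that theorem, multiply by $\e^{1/p}$ and let $\e\to0$. By periodicity we get \eqref{maineq} for the functions $\mc Tf_\nu$ on $[0,1]\times\R$. Lemma \ref{transfer}, applied to $\sum f_\nu$ and to each $f_\nu$, finishes the proof. \qed

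\subsection{Examples and sharpness of \eqref{maineq}}

For $p<6$, take a single nonzero $f_\nu$.

For $p>6$ we use the bump example of \cite{FGM}. Passing to a run of comparable length, we may assume that Lemma \ref{transfer} applies. Let $f_{(n)}(t)=e(a_nt)\psi(\Delta t)$ for every $n$. Interpolating between $L^2$ and $L^\infty$ in $x$ gives $\|\mc Tf_\nu\|_p^p\lesssim L^{p-1}/\Delta$. On the other hand, $|\sum_\nu\mc Tf_\nu|\gtrsim HL$ when $|x|\le c/(HL)$ and $|t|\le c/(H^2\Delta)$. So the constant in \eqref{maineq} is $\gtrsim H^{1/2-3/p}$.

For $p=6$, suppose that $a_n$ is within $\Delta/6$ of a quadratic polynomial for $n\le H'L$, where $H'\le H$. Let $f_\nu(t)=e(a_{\nu L}t)\psi(\Delta t)$ for $\nu\le H'$, and $f_\nu=0$ otherwise. The Fourier transform of $\psi^6$ is nonnegative, and it is $\gtrsim1$ on $[-1,1]$. Hence
\begin{equation}\label{count}
\Delta\int\Big|\sum_\nu f_\nu\Big|^6\gtrsim\#\Big\{\nu_1,\dots,\nu_6\le H':\Big|\sum_{i=1}^3(a_{\nu_iL}-a_{\nu_{i+3}L})\Big|\le\Delta\Big\}.
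\end{equation}
The right side counts every solution of the system
\[
\nu_1+\nu_2+\nu_3=\nu_4+\nu_5+\nu_6,\qquad\nu_1^2+\nu_2^2+\nu_3^2=\nu_4^2+\nu_5^2+\nu_6^2,
\]
and there are $\gtrsim H'^3\log H'$ of these \cite{B}. Since $\|f_\nu\|_6^6\sim1/\Delta$, the constant in \eqref{maineq} is $\gtrsim(\log H')^{1/6}$.

For $a_n=n/N+\theta n^2/(2N^2)$ we take $H'=H$. For $a_n=-\log(N+HL+1-n)$ with $HL\le N^{1/2}$, the error in the quadratic Taylor expansion is $\mc O((H'L/N)^3)$. Since $N/L\ge H^2$, we may take $H'\sim H^{2/3}$. In both cases $\log H'\sim\log H$ for large $H$.

\subsection{Two applications}

\begin{proof}[Proof of Corollary \ref{poly}]
Apply Theorem \ref{main} with $L=1$ to the functions $b_ne(a_nt)\psi(c(t-t_0)/T)$, where $t_0$ is the center of $B$ and $c$ is a small constant. For the count, take the sequence of logarithms with $L=1$ and $H'=H=\lfloor N^{1/2}\rfloor$ in \eqref{count}, which holds for every sequence. If $|n_1n_2n_3-n_4n_5n_6|\le N$, then the logarithms of the two products differ by at most $N^{-2}=\Delta$. By Theorem \ref{main}, the left side of \eqref{count} is $\lesssim H^3\log H$.
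\end{proof}

\begin{corollary}\label{long}
Let $\{a_n\}_{n=1}^{HL}$ be a generalized Dirichlet sequence with $\theta=1$, $HL\le N$ and $L\le N^{1/2}$. If $2\le p<6$ and $\supp\widehat{f_\nu}\subset I_\nu$, then
\[
\Big\|\sum_\nu f_\nu\Big\|_{L^p(\R)}\lesssim_pN^{\frac14-\frac1{2p}}\Big(\sum_\nu\|f_\nu\|_{L^p(\R)}^2\Big)^{1/2}.
\]
\end{corollary}

\begin{proof}
We follow \cite[Section 7]{FGM}. Group the $I_\nu$ into $\mc O(N^{1/2})$ runs of at most $\lfloor N^{1/2}/L\rfloor$ members, all but the last being full. The gaps of the sequence are $\sim1/N$, so the runs lie in intervals of length $\mc O(N^{-1/2})$ whose doubles have bounded overlap. Interpolation between $L^2$ and $L^\infty$ decouples the runs with constant $\mc O((N^{1/2})^{1/2-1/p})$. The proof of Theorem \ref{main} applies to each run.
\end{proof}

The example in \cite[Section 7]{FGM} shows that the factor in Corollary \ref{long} is optimal up to a constant for this class of sequences.

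\end{document}
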